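\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[text={425pt,650pt},centering]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ep}{\varepsilon}
\newcommand{\gam}{\gamma}
\newcommand{\ol}{\overline}

\begin{document}

\title[Convergence rate for self-avoiding walks]
{An improved convergence rate for the number of self-avoiding walks in three and four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $c_n$ count the $n$-step self-avoiding walks on $\Z^d$, and let $\mu$ be the connective constant. For $d=3,4$, we prove that $c_n\le \mu^n\exp(Cn^{1/d}\log^2 n)$, with corresponding lower bounds for bridges and polygons. This lowers the exponent $2/(d+2)$ obtained by Kesten in 1964. The proof resembles the scheme by which Burago and Tran--Yu reversed a subadditive inequality: cut a curve, translate the pieces, and join them by connectors. Combining the bound with their curve cutting lemma, we also obtain a large deviation estimate for the endpoint that is uniform down to zero speed.
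\end{abstract}

\section{Introduction}

We first recall the counting problem. A \emph{self-avoiding walk} is a nearest-neighbor path in $\Z^d$ that visits no vertex twice. Let $c_n$ be the number of such walks $\gam$ with $n$ steps and $\gam(0)=0$. Write $\gam_1$ for the first coordinate of $\gam$. The walk is a \emph{bridge} if
\[
\gam_1(0)<\gam_1(t)\le \gam_1(n)\qquad\text{for }1\le t\le n.
\]
Let $b_n$ be the number of $n$-step bridges from $0$, and let $p_n$ be the number of $n$-step self-avoiding polygons up to translation. Splitting walks and concatenating bridges give
\[
c_{n+k}\le c_nc_k,\qquad b_nb_k\le b_{n+k}.
\]
Hence the \emph{connective constant} $\mu=\lim_{n\to\infty}c_n^{1/n}$ exists, and
\begin{equation}\label{fekete}
b_n\le\mu^n\le c_n.
\end{equation}
We refer to \cite{MS} for background. Neither inequality comes with a rate, and our aim is to bound the loss in each. Set
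\[
E(n)=n^{1/d}\log^2 n.
\]

\begin{thm}\label{thm:main}
Let $d\in\{3,4\}$. There is $C>0$ such that, for all $n\ge2$,
\[
\mu^ne^{-CE(n)}\le b_n\le c_n\le\mu^ne^{CE(n)}.
\]
Moreover, $p_n\ge\mu^ne^{-CE(n)}$ for all even $n\ge4$.
\end{thm}

\subsection{Brief history}
The ratio $c_n/\mu^n$ is predicted to grow like a power of $n$ for $d=2,3$, and like $(\log n)^{1/4}$ for $d=4$. The rigorous results closest to ours are the following.

\begin{enumerate}
\item Hammersley and Welsh \cite{HW} unfolded walks into bridges and proved $c_n\le\mu^n\exp(C\sqrt n)$ for every $d\ge2$.

\item Kesten \cite{Kesten} proved
\[
c_n\le\mu^n\exp\big(Cn^{2/(d+2)}\log n\big);
\]
see also \cite[Section 3.3]{MS}. To our knowledge, this has remained the best bound for $d=3,4$. Theorem \ref{thm:main} replaces the exponent $2/5$ by $1/3$ on $\Z^3$, and $1/3$ by $1/4$ on $\Z^4$.

\item For $d\ge5$, Hara and Slade \cite{HS} showed that $c_n/\mu^n$ converges. For $d=4$, the logarithmic correction is known for the susceptibility of a weakly self-avoiding model \cite{BBS}.

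\item Hutchcroft \cite{Hut} replaced $C\sqrt n$ by $o(\sqrt n)$, using the sub-ballisticity theorem of Duminil-Copin and Hammond \cite{DH}. Duminil-Copin, Ganguly, Hammond and Manolescu \cite{DGHM} gained a power of $n$ on the hexagonal lattice, and on $\Z^2$ for infinitely many $n$. These results do not improve Kesten's bound for $d\ge3$.
\end{enumerate}

We do not reach the predicted polynomial bound, and we prove nothing new for $d=2$.

\subsection{Connection with periodic homogenization}
A similar difficulty arises for the least action $m(t,0,y)$ of a periodic Lagrangian. The inequality $m(2t,0,2y)\le2m(t,0,y)+C$ is easy, and the rate of homogenization depends on reversing it. Tran and Yu \cite{TY} did so by adapting an argument of Burago \cite{Burago}. They cut a minimizer into a few pieces, translate the pieces, and join them by short connectors, paying a bounded amount for each cut.

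We also cut and rejoin pieces, to turn an arbitrary walk into a bridge. The obstacle is that an endpoint may lie deep inside the walk, and a path leading it out will meet the rest of the walk. The proof has two steps.

\medskip
\noindent{\bf Step 1.} We construct a family of connectors that leads far from the endpoint and meets the walk rarely. A straight connector loses a constant factor at each step, so we mostly use blocks that are themselves self-avoiding walks. At each scale one of two things happens. If the blocks have few steps, a randomly placed connector rarely meets the walk. If they have many steps, the walk itself is crumpled at that scale, and most blocks can be placed in empty space.

\medskip
\noindent{\bf Step 2.} We cut out a short piece of the walk that crosses the slab containing the endpoint, and move it to the far end of the connector. We then cut the resulting path at its self-intersections and stack all the pieces into one bridge. Each cut costs a power of $n$.
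\medskip

In \cite{Burago,TY}, a topological lemma keeps the number of cuts small. In the proof of Theorem \ref{thm:main}, averaging over the connector does this. The topological lemma itself is needed for our second result.

Several tools are classical: the decomposition of \cite{HW}, the finite-size criterion of Simon and Lieb \cite{Simon,Lieb}, and loop erasure \cite{Lawler}. Inserting decay estimates for bridges into the Hammersley--Welsh product is the idea of \cite{Hut}, and \cite{DGHM} also gains by adding auxiliary self-avoiding pieces. With straight connectors only, Step 2 gives Kesten's exponent, and we claim no novelty for that case. The improvement comes from Step 1.

\subsection{Deviations of the endpoint}
Let $\mathbb P_n$ be the uniform measure on $n$-step self-avoiding walks from $0$. The next result is the analogue of the estimate $|m-\ol m|\le C$ in \cite{TY}.

\begin{thm}\label{thm:main2}
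Let $d\in\{3,4\}$. There are $C>0$ and a convex function $I:[0,1/2]\to[0,\infty)$ with $I(0)=0$ such that, for all integers $n\ge2$ and $0\le h\le n/2$,
\[
\Big|\log\mathbb P_n\big(\gam_1(n)\ge h\big)+nI\Big(\frac hn\Big)\Big|\le CE(n).
\]
\end{thm}

By \cite{DH}, $I(v)>0$ for $v>0$. Ornstein--Zernike theory \cite{Ioffe} gives finer asymptotics in the ballistic regime. The point of Theorem \ref{thm:main2} is that $C$ stays bounded as $h/n\to0$. For a different approach to rates in subadditive limits, see \cite{Alexander}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} fixes notation and recalls the known tools. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorem \ref{thm:main2} in Section \ref{sec:proof2}.

\section{Preliminaries}\label{sec:prelim}
Throughout, $d\in\{3,4\}$, and $C$ denotes constants depending only on $d$.

\subsection{Weights and unfolding}
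A \emph{path} is a finite nearest-neighbor path, and a \emph{walk} is a self-avoiding path. We write $|\gam|$ for the number of steps. Paths are counted up to translation, and are translated as needed when concatenated. Put $z=1/\mu$ and $\Lambda_s=[-s,s]^d$. For a family $\cA$ of walks and $\ep\ge0$, define
\[
w_\ep(\cA)=\sum_{\gam\in\cA}(ze^{-\ep})^{|\gam|}.
\]
We call $w=w_0$ the \emph{weight}.

The \emph{height} of a vertex is its first coordinate, and the other coordinates are \emph{lateral}. Unless stated otherwise, \emph{reflection} means changing the sign of the height. A \emph{crossing} is a walk that starts at one of its lowest vertices and ends at one of its highest. Its \emph{span} is the difference of these heights. A bridge is thus a crossing whose first vertex is its only lowest one. Prepending the step $e_1$ turns a crossing into a bridge.

Let $\eta$ be a walk starting at one of its lowest vertices. Put $t_0=0$. As long as $t_{i-1}<|\eta|$, let $t_i$ be the last time in $[t_{i-1},|\eta|]$ at which the height is maximal (for odd $i$) or minimal (for even $i$). This cuts $\eta$ into \emph{pieces} $\eta[t_{i-1},t_i]$, which are crossings once the even ones are reflected. Their spans satisfy
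\[
a_1\ge a_2\ge\cdots,
\]
and after time $t_{i-1}$ the walk stays between the heights of $\eta(t_{i-1})$ and $\eta(t_i)$. If $\eta(0)$ is the only lowest vertex, then the pieces are bridges and their spans decrease strictly. This is the decomposition of \cite{HW}.

\begin{lem}\label{lem:basic}
Let $h,s\ge1$ be integers.
\begin{itemize}
\item[(a)] The bridges of span $h$ have total weight at most $1$.
\item[(b)] The walks from $0$ contained in $\Lambda_s$ have total weight at most $e^{Cs}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\cA$ be the family in (a), and let $\ep>0$. Concatenation is injective on $\cA^k$, so
\[
w_\ep(\cA)^k\le\sum_n c_n(ze^{-\ep})^n<\infty\qquad\text{for all }k.
\]
Hence $w_\ep(\cA)\le1$, and we let $\ep\to0$.

For (b), cut the walk at its last lowest vertex, reverse the first part, and prepend $e_1$ to that part. Each of the two resulting walks starts at its only lowest vertex. It therefore decomposes into bridges with distinct spans, all at most $2s+1$. By (a), the total weight is at most $\mu\,4^{2s+1}$.
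\end{proof}

\subsection{A topological lemma}
The following consequence of the Borsuk--Ulam theorem is from \cite{Burago}. A proof, attributed to Burago and Perelman, is given in \cite[Lemma 2.1]{TY}.

\begin{lem}\label{lem:top}
For every continuous $\xi:[0,k]\to\R^q$, there are at most $(q+1)/2$ intervals with disjoint interiors over which the increments of $\xi$ sum to $(\xi(k)-\xi(0))/2$.
\end{lem}

We apply it with $q=2$, where one interval suffices.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Blocks and regular walks}
For an integer $s\ge1$, let $\mathcal E_s$ be the finite family of walks from $0$ that end at their first visit to $\{|x|_\infty=s\}$. Every walk $\gam$ splits into consecutive members of $\mathcal E_s$, followed by a remainder that stays in $\Lambda_{s-1}$ relative to its starting point. Let $N_s(\gam)$ be the number of these members, and call their terminal times the \emph{exit times}.

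If $w(\mathcal E_s)<1$, this splitting would give $\sum_nc_nz^n<\infty$, contrary to \eqref{fekete}. Thus $w(\mathcal E_s)\ge1$, and we may define $\ep_s>0$ and $\ell(s)$ by
\[
w_{\ep_s}(\mathcal E_s)=e^{-\sqrt s},\qquad \ell(s)=\frac1{\ep_s\sqrt s}.
\]
Since $w_\ep(\mathcal E_s)\le\sum_{k\ge s}(2de^{-\ep})^k$, we have $\ep_s\le C$.

We have no useful estimate of $\ell(s)$. Instead, the next two lemmas show that a small value and a large value are both helpful.

\begin{lem}\label{lem:block}
For each $s\ge1$, there are an integer $H_s\in[2\sqrt s,4s]$ and a family $\cA_s$ of bridges from $0$ to $H_se_1$, called blocks, with the following properties. Each block lies in $\Lambda_{4s}$ and has at most $C\ell(s)H_s$ steps, and
\[
w(\cA_s)\ge\exp\Big(-\frac{CH_s\log(2s)}{\sqrt s}\Big).
\]
\end{lem}

\begin{proof}
Write $\ep=\ep_s$. Let $B_h$ be the $w_\ep$-weight of the bridges from $0$ that have span $h$ and all lateral coordinates in $[-2s,2s]$. By Lemma \ref{lem:basic}(a), $B_h\le1$.

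By symmetry, the members of $\mathcal E_s$ ending at height $s$ have $w_\ep$-weight at least $e^{-\sqrt s}/(2d)$. Cut such a walk at its last lowest vertex. The second part is a bridge with span in $[s,2s]$. Reverse the first part, prepend $e_1$, and decompose it into bridges with distinct spans. All these bridges satisfy the lateral restriction. Hence
\begin{equation}\label{product}
\frac{e^{-\sqrt s}}{2d}\le\mu e^{\ep}\prod_{h=1}^{2s}(1+B_h)\sum_{h=s}^{2s}B_h.
\end{equation}
Let $A\ge1$, and suppose that $B_h<e^{-Ah/\sqrt s}$ for all integers $h\in[\sqrt s,2s]$. The product in \eqref{product} is then at most $2^{\sqrt s}e^{\sqrt s/A}\le e^{2\sqrt s}$, and the sum is at most $(s+1)e^{-A\sqrt s}$. For a sufficiently large $A=A(d)$, this contradicts \eqref{product} for every $s$. We fix such an $A$, and an integer $h\in[\sqrt s,2s]$ with
\[
B_h\ge e^{-Ah/\sqrt s}.
\]

Put $L=(Ah/\sqrt s+1)/\ep$, so that $L\le(A+1)\ell(s)h$. By Lemma \ref{lem:basic}(a), the bridges with more than $L$ steps contribute at most $e^{-\ep L}\le B_h/e$ to $B_h$. The remaining bridges have at most $(4s+1)^{d-1}$ possible endpoints. Those with one particular endpoint therefore have weight at least
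\[
\tfrac12(4s+1)^{1-d}e^{-Ah/\sqrt s}.
\]
Let $\cA_s$ consist of the concatenations of two such bridges, with all lateral coordinates of the second one negated. Put $H_s=2h$. The weight of $\cA_s$ is at least the square of the last display. Since $H_s\ge2\sqrt s$, the stated bounds follow.
\end{proof}

\begin{lem}\label{lem:regular}
There is a constant $C_1$ with the following property. Call an $n$-step walk $\gam$ regular if
\begin{equation}\label{regular}
N_s(\gam)\le\frac{n}{\ell(s)s}+C_1\sqrt s\qquad\text{for all }s\in\{4,4^2,4^3,\dots\}.
\end{equation}
Then at least half of the $n$-step walks are regular.
\end{lem}

\begin{proof}
By Lemma \ref{lem:basic}(b), the $n$-step walks with $N_s=k$ have weight at most
\[
e^{\ep_sn}\,w_{\ep_s}(\mathcal E_s)^k\,e^{Cs}=\exp(\ep_sn-k\sqrt s+Cs).
\]
The right side of \eqref{regular} equals $(\ep_sn+C_1s)/\sqrt s$. Summing over larger $k$, we find that the walks violating \eqref{regular} at scale $s$ have weight at most $2e^{(C-C_1)s}$. For large $C_1$, the sum over $s$ is at most $1/2\le c_nz^n/2$.
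\end{proof}

A walk $\gam$ is covered by $N_s(\gam)+1$ translates of $\Lambda_s$. So if $\gam$ is regular and $s=4^j$ with $j\ge1$, then
\begin{equation}\label{nbhd}
\#\{x\in\Z^d:{\rm dist}_\infty(x,\gam)\le4s\}\le C\Big(\frac{ns^{d-1}}{\ell(s)}+s^{d+1/2}\Big).
\end{equation}

\subsection{Connectors}
Let $n$ be large, and set
\[
T=\lceil n^{1/d}\rceil,\qquad s_j=4^j,\qquad \rho_j=2^jT=T\sqrt{s_j},\qquad \ell_j=\ell(s_j).
\]
Let $J_0$ be the least $j\ge0$ with $\rho_j^d\ge n^2/T^2$. Since $n\le T^d$ and $d\le4$, we have $2^{J_0}\le2T^{(d-2)/d}\le2\sqrt T$. Thus
\begin{equation}\label{ssmall}
J_0\le C\log n,\qquad s_j\le4T\quad\text{for }j\le J_0.
\end{equation}
Let $J$ be the largest integer in $[0,J_0]$ such that
\begin{equation}\label{stop}
\ell_j\rho_j\le n/T\qquad\text{for all }1\le j\le J.
\end{equation}

\begin{lem}\label{lem:connector}
Let $\Gamma$ be a set of vertices of a regular $n$-step walk, after any translation and possibly a reflection. Let $\beta$ be a crossing with at most $n/T$ steps, and assume that $\beta$ has no steps if $J<J_0$. Then there is a family $\Omega$ of crossings from $0$ such that
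\[
w(\Omega)\ge\exp(-CT\log^2n),
\]
and every $\omega\in\Omega$ has the following properties.
\begin{itemize}
\item[(a)] Its last vertex is its only highest one, and its span is at least $2\rho_J$.
\item[(b)] $|\omega|\le C(n/T)\log n$.
\item[(c)] The concatenation $\omega\beta$ has at most $CT\log n$ vertices in $\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
We construct $\omega$ at random. Let $v^0,\dots,v^J$ be independent, with $v^j$ uniform on $([2\rho_j,3\rho_j)\cap\Z)^d$. They determine a staircase of straight \emph{runs}. It begins with $16T$ steps in direction $e_1$. Next come stages $0,\dots,J$, where stage $j$ consists of the runs $v^j_1e_1,\dots,v^j_de_d$. It ends with $16T+1$ steps in direction $e_1$.

In each run of stage $j\ge1$, mark as many consecutive \emph{slots} of length $H_{s_j}$ as possible, starting at distance $4ds_j$ from the beginning of the run and leaving at least $4ds_j$ steps at its end. By \eqref{ssmall}, at most $CT$ steps of the run lie outside the slots. Call stage $j$ \emph{light} if
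\[
\ell_j\le T\rho_j^{d-1}/n,
\]
and \emph{heavy} otherwise. In a light stage, we fill every slot. In a heavy stage, we fill a slot exactly when its first vertex has $\ell^\infty$ distance greater than $4s_j$ from $\Gamma$.

To fill a slot means to replace it by a block from $\cA_{s_j}$, with coordinates permuted so that it points along the run. The blocks are chosen independently, with probabilities proportional to their weights. All other steps stay straight. This defines $\omega$.

Each modified run is a concatenation of bridges in its own direction, so it is self-avoiding. Within a run, the sum of all coordinates at any interior vertex lies strictly between its values at the two ends. Indeed, the transverse coordinates of a block change this sum by at most $4(d-1)s_j<4ds_j$. Hence different runs meet only at their common endpoints, and $\omega$ is a walk. Blocks deviate from their run by at most $4s_j\le16T$ in each transverse coordinate. The first and last runs therefore ensure that $\omega$ is a crossing satisfying (a).

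Let $X$ be the number of steps of $\omega$ that stay straight. Let $Y$ be the number of vertices of the blocks and of the translated $\beta$ that lie in $\Gamma$. We claim that
\begin{equation}\label{expect}
\mathbb E(X+Y)\le CT\log n.
\end{equation}
The steps outside the slots contribute at most $CT\log n$. Now fix $j\ge1$. Given all the $v^i$ with $i\ne j-1$, the starting point of stage $j$ is uniform on a cube of $(\rho_j/2)^d$ vertices.

If stage $j$ is light, its shape relative to its starting point is independent of $v^{j-1}$. Its blocks have at most $C\ell_j\rho_j$ vertices. The expected number of them in $\Gamma$ is thus at most
\[
C\ell_j\rho_j\cdot\frac{n}{\rho_j^d}\le CT.
\]

If stage $j$ is heavy, its blocks avoid $\Gamma$. The positions of its slots relative to its starting point depend only on $v^j$, and their total length is at most $C\rho_j$. By \eqref{nbhd}, the expected total length of the unfilled slots is at most
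\begin{align*}
\frac{C}{\rho_j^{d-1}}\Big(\frac{ns_j^{d-1}}{\ell_j}+s_j^{d+1/2}\Big)
&\le C\Big(\frac{n^2s_j^{d-1}}{T\rho_j^{2d-2}}+\frac{s_j^{d+1/2}}{\rho_j^{d-1}}\Big)\\
&=C\Big(\frac{n^2}{T^{2d-1}}+\frac{s_j^{(d+2)/2}}{T^{d-1}}\Big)\le CT.
\end{align*}
Here we used $\rho_j^2=T^2s_j$, $n\le T^d$, and \eqref{ssmall}.

Finally, if $J<J_0$, then $\beta$ contributes at most $1$ to $Y$. If $J=J_0$, averaging over $v^J$ bounds its expected contribution by
\[
(n/T+1)(n+1)\rho_J^{-d}\le CT.
\]
Summing over the stages proves \eqref{expect}.

By Markov's inequality, we can fix $v^0,\dots,v^J$ so that $X+Y\le CT\log n$ with conditional probability at least $1/2$. This choice determines $X$ and the filled slots. Let $\Omega$ be the set of outcomes satisfying the inequality. Distinct choices of blocks give distinct walks, so Lemma \ref{lem:block} yields
\[
w(\Omega)\ge\frac12z^X\prod_{j=1}^J\exp\Big(-\frac{C\rho_j\log(2s_j)}{\sqrt{s_j}}\Big)\ge\exp(-CT\log^2n).
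\]
For $\omega\in\Omega$, we have $|\omega|\le X+C\sum_{j=1}^J\ell_j\rho_j$, so \eqref{stop} gives (b). The walk $\omega\beta$ has at most $2X+Y$ vertices in $\Gamma$, which gives (c).
\end{proof}

\subsection{Cutting and reassembling}
We can now reverse \eqref{fekete}, up to the stated error.

\begin{lem}\label{lem:reverse}
For every large $n$, there is an integer $k\in[n,n+Cn^{1-1/d}\log n]$ such that
\[
c_nz^n\le e^{CE(n)}b_kz^k.
\]
\end{lem}

\begin{proof}
Let $\gam$ be a regular $n$-step walk. Cut it at its last lowest vertex and reverse the first part. This gives two walks, each starting at a lowest vertex. We treat them separately; let $\eta$ be one of them.

\smallskip
\noindent\emph{Cutting.} Decompose $\eta$ into pieces with spans $a_1\ge a_2\ge\cdots$, as in Section \ref{sec:prelim}, and put $K=5T$. If there are at most $K$ pieces, we keep them all and use the connector with no steps, which has weight $1$.

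Otherwise, let $\tau$ be the part of $\eta$ after its first $K$ pieces. Reflect it if necessary so that it starts at a lowest vertex. All its heights then lie between the initial one and the initial one plus $a_{K+1}$. We choose $\beta$ as follows.

If $J=J_0$, let $\beta$ be a shortest one among the first $K$ pieces, reflected if necessary to be a crossing. It has at most $n/K$ steps, and its span is at least $a_{K+1}$. We keep the other $K-1$ pieces.

If $J<J_0$, let $\beta$ have no steps, and keep all of the first $K$ pieces. In this case we claim that
\begin{equation}\label{thin}
a_{K+1}<2\rho_J.
\end{equation}
Write $s=s_{J+1}$ and $\rho=\rho_{J+1}=2\rho_J$. By the definition of $J$, we have $\ell(s)\rho>n/T$. So \eqref{regular} gives
\[
N_s(\gam)\le T\rho/s+C_1\sqrt s.
\]
Between consecutive exit times, the height of $\gam$ varies by at most $2s$. Also $\rho/s\ge\sqrt T/2\ge4$. A piece of span at least $\rho$ therefore contains at least $\rho/(2s)-1\ge\rho/(4s)$ exit times in the interior of its time interval. The number of such pieces is at most
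\[
\frac{4s}{\rho}N_s(\gam)\le4T+\frac{4C_1s}{T}\le4T+16C_1<K.
\]
This proves \eqref{thin}.

\smallskip
\noindent\emph{Connecting.} Translate $\tau$ so that it ends at $0$, and apply Lemma \ref{lem:connector} with $\Gamma$ equal to its vertex set. For $\omega\in\Omega$, form the path
\[
W=\tau\,\omega\,\beta.
\]
It starts at one of its lowest vertices. It ends at one of its highest, because either $\beta$ or $\omega$ has span at least $a_{K+1}$. The path $\tau$ is self-avoiding, and so is $\omega\beta$ by Lemma \ref{lem:connector}(a). Thus Lemma \ref{lem:connector}(c) gives
\[
D(W):=|W|+1-\#\{\text{vertices of }W\}\le CT\log n.
\]

If $W$ is not self-avoiding, take the first time at which it returns to a vertex, and erase the loop just completed. This lowers $D$ by at least $1$. After at most $CT\log n$ erasures, we reach a walk with the same endpoints as $W$ and no new vertices. That walk is a crossing.

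Each erased loop has no repeated vertex other than its common initial and final one. Choose on it a lowest vertex and a different highest vertex. The two arcs from the former to the latter are crossings. This includes the case of a loop with two steps.

\smallskip
\noindent\emph{Reassembling.} Carry out this construction for both halves of $\gam$, with connectors $\omega$ and $\omega'$. Collect the kept pieces, reflected where necessary, the loop-erased paths, and the arcs of the loops. This is a list of $q\le CT\log n$ crossings, with $n+|\omega|+|\omega'|$ steps in total. Prepend $e_1$ to each and concatenate them. The result is a bridge with
\[
k=n+|\omega|+|\omega'|+q
\]
steps. By Lemma \ref{lem:connector}(b), $n\le k\le n+L$, where $L=Cn^{1-1/d}\log n\le n$.

We check that few triples $(\gam,\omega,\omega')$ give the same bridge. For each half, record the following data:
\begin{itemize}
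\item the numbers of kept pieces and of loops, and the lengths of all crossings in the list;
\item for each loop, the time at which it began and the position of its initial vertex along its two arcs;
\item the lengths of $\tau$ and of the connector, and the original index of $\beta$, if any.
\end{itemize}
The lengths let us split the bridge into the listed crossings. Reinserting the loops in reverse order recovers $W$, and hence $\tau$, the connector, and $\beta$. The reflections are determined by the parities of the indices, so we recover both halves of $\gam$. The data consist of at most $CT\log n$ integers in $[0,2n]$. Each bridge therefore arises from at most $\exp(CT\log^2n)$ triples.

We now sum $z^{n+|\omega|+|\omega'|}=\mu^qz^k$ over all triples. Lemmas \ref{lem:regular} and \ref{lem:connector} bound this sum from below, and the preceding count bounds it from above. We obtain
\[
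\frac12c_nz^n\exp(-CT\log^2n)\le\exp(CT\log^2n)\sum_{n\le k\le n+L}b_kz^k.
\]
Taking the largest term of the sum completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to consider large $n$. Since $b_kz^k\le1$, Lemma \ref{lem:reverse} gives the upper bound on $c_n$.

For bridges, put $f(k)=-\log(b_kz^k)$, a subadditive function. Given a large integer $N$, apply Lemma \ref{lem:reverse} with $n=N-\lceil CN^{1-1/d}\log N\rceil$. Since $c_nz^n\ge1$, we get $k\in[N/2,N]$ with $f(k)\le CE(N)$. Thus
\[
f(N)\le CE(N)+f(N-k),\qquad 0\le N-k\le N/2.
\]
Iterating until the argument is bounded gives $f(N)\le CE(N)$.

For polygons, we use the classical inequality $p_{2n+2}\ge C^{-1}n^{-C}b_n^2$ for $n\ge1$; see \cite[Theorem 3.2.4]{MS}.
\end{proof}

\begin{rem}
The exponent $1/d$ is the natural limit of this argument. A walk may fill a cube of side $n^{1/d}$, and every path from the center of that cube to its boundary then meets the walk at least a constant times $n^{1/d}$ times. To go further along these lines, one would have to show that such dense configurations are unlikely.
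\end{rem}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof2}
Let $b(k,g)$ be the number of $k$-step bridges of span $g$, with $b(0,0)=1$. For integers $0\le h\le n$, define
\[
m(n,h)=\min\big\{-\log\big(b(k,g)z^k\big):k\le n,\ g\ge h\big\}.
\]
This function is nonincreasing in $n$, and it is subadditive because bridges can be concatenated. By \eqref{fekete} and by considering a straight walk, $0\le m(n,h)\le h\log\mu$. Hence the limit
\[
\ol m(n,h)=\lim_{k\to\infty}\frac{m(kn,kh)}k
\]
exists, is homogeneous and subadditive, and satisfies $\ol m\le m$. We can therefore write $\ol m(n,h)=nI(h/n)$. The function $I$ is convex on the rationals in $[0,1]$, and $0\le I(v)\le v\log\mu$. It extends continuously to $[0,1/2]$.

We will use the following observation. Suppose that a walk ends $g\ge0$ units above its starting height. Then it contains a bridge of span $g$. Indeed, stop at the first visit to the final height, and start at the last visit to the initial height up to that time. Theorem \ref{thm:main} allows us to discard the two remaining parts cheaply.

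\subsection{Upper bound}
An $n$-step walk with $\gam_1(n)\ge h$ is the concatenation of a walk, a bridge of span at least $h$, and another walk. We sum over the lengths and the span, and apply Theorem \ref{thm:main} to the two outer walks. Since $c_nz^n\ge1$, this gives
\begin{equation}\label{upper}
\mathbb P_n(\gam_1(n)\ge h)\le e^{-m(n,h)+CE(n)}\le e^{-\ol m(n,h)+CE(n)}.
\end{equation}

\subsection{Lower bound}
Here we need $m$ to be almost superadditive, as in \cite[Lemma 3.2]{TY}.

\begin{lem}\label{lem:super}
For integers $n\ge2$ and $0\le h\le n$,
\[
2m(n+2,h)\le m(2n,2h)+CE(n).
\]
\end{lem}

\begin{proof}
We may assume that $h\ge1$. Let $(k,g)$ attain the minimum defining $m(2n,2h)$, and let $\gam$ be a $k$-step bridge of span $g$. Apply Lemma \ref{lem:top} to the linearly interpolated curve $\xi(t)=(\gam_1(t),t)$. It gives an interval of length $k/2$ on which the height increases by $g/2$.

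Round the endpoints of this interval to the nearest integers, and cut $\gam$ there into three parts. The middle part has at most $n+1$ steps and gains height at least $h-1$. The same holds for the two outer parts taken together. From each part, extract a bridge whose span is the positive part of its gain. Then $\gam$ is a concatenation of these three bridges and four other walks, any of which may have no steps.

There are at most $n^C$ choices for the seven lengths and the three spans. Fix one such choice. By Theorem \ref{thm:main}, the four other walks contribute a weight of at most $e^{CE(n)}$. Appending the step $e_1$ to the middle bridge gives a bridge with at most $n+2$ steps and span at least $h$. So the middle bridge contributes at most $\mu e^{-m(n+2,h)}$. Concatenating the two outer bridges and appending $e_1$ gives the same bound for their joint contribution. Therefore
\[
e^{-m(2n,2h)}=b(k,g)z^k\le n^C\mu^2e^{CE(n)}e^{-2m(n+2,h)}.\qedhere
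\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We may assume that $n\ge8$. Put $n_j=2^j(n-4)+4$, so that $n_0=n$ and $n_{j+1}=2(n_j-2)$. Since $h\le n-4$, Lemma \ref{lem:super} gives
\[
m(n_j,2^jh)\le\tfrac12m(n_{j+1},2^{j+1}h)+CE(n_j).
\]
We have $\sum_j2^{-j}E(n_j)\le CE(n)$ and $m(n_j,2^jh)\le m(2^j(n-4),2^jh)$. Iteration thus yields
\[
m(n,h)\le\ol m(n-4,h)+CE(n).
\]
Next, observe that
\[
(n-h)\,(n-4,h)=(n-h-4)\,(n,h)+4h\,(1,1).
\]
As $h\le n/2$, homogeneity and subadditivity give $\ol m(n-4,h)\le\ol m(n,h)+4\log\mu$. Hence
\begin{equation}\label{mrate}
m(n,h)\le\ol m(n,h)+CE(n).
\end{equation}

Let $(k,g)$ attain the minimum defining $m(n,h)$. Follow a $k$-step bridge of span $g$ by any bridge with $n-k$ steps. The result is an $n$-step walk ending at height at least $h$. By Theorem \ref{thm:main} and \eqref{mrate},
\[
\mathbb P_n(\gam_1(n)\ge h)\ge e^{-m(n,h)}\,\frac{b_{n-k}z^{n-k}}{c_nz^n}\ge e^{-\ol m(n,h)-CE(n)}.
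\]
Together with \eqref{upper}, this proves the theorem.
\end{proof}

\end{document}
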